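\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Scattering for slightly supercritical gKdV]{Rigidity of solitons and the sharp scattering threshold for slightly supercritical generalized KdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing generalized KdV equation
\begin{equation*}
\partial_tu+\partial_x(\partial_x^2u+|u|^{p-1}u)=0
\end{equation*}
for all $p$ in an interval $(5,p_0)$. We prove that $H^1$ solutions below the mass-energy and mass-gradient thresholds of the ground state scatter, and that at the threshold only solitons fail to scatter in both time directions. Both facts follow from a dichotomy between scattering and local convergence to a soliton, which also holds above the threshold.
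\end{abstract}
\maketitle

\section{Introduction}\label{S:1}

This paper concerns the long time behavior of large real-valued solutions of the initial value problem (IVP)
\begin{equation}\label{GKDV}
\begin{cases}
\partial_tu+\partial_x(\partial_x^2u+f(u))=0,\qquad x,t\in\R,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
where $f(u)=|u|^{p-1}u$ and $p\geq5$. The flow conserves the mass and the energy
\begin{equation*}
M(u)=\int u^2\,dx,\qquad E(u)=\int\Big(\frac12(\partial_xu)^2-F(u)\Big)dx,\qquad F(u)=\frac{|u|^{p+1}}{p+1}.
\end{equation*}
It commutes with translations, with $u\mapsto-u$, with the reflection $(t,x)\mapsto(-t,-x)$ and with the scaling $u\mapsto\lambda^\nu u(\lambda^3t,\lambda x)$, which preserves the $\dot H^s$ norm. Here
\begin{equation*}
\nu=\frac2{p-1},\qquad s=\frac12-\nu .
\end{equation*}
The equation is thus mass critical for $p=5$ and mass supercritical for $p>5$. Set
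\begin{equation*}
Q_p(x)=\Big(\frac{p+1}2\sech^2\frac{(p-1)x}2\Big)^{\frac1{p-1}},\qquad
Q_{\lambda,y}(x)=\lambda^{-\nu}Q_p\Big(\frac{x-y}\lambda\Big),\qquad Q=Q_5 .
\end{equation*}
The ground state $Q_p$ solves $Q_p''+Q_p^p=Q_p$, the \emph{solitons} $\pm Q_{\lambda,y+t/\lambda^2}$ solve \eqref{GKDV}, and
\begin{equation}\label{NORMS}
\|Q_{\lambda,y}\|_2=\lambda^s\|Q_p\|_2,\qquad \|Q_{\lambda,y}'\|_2=\lambda^{s-1}\|Q_p'\|_2 .
\end{equation}

For a time interval $I$ we use the norms
\begin{equation*}
\|u\|_{S(I)}=\|u\|_{L^5_xL^{10}_t(\R\times I)},\qquad
\|u\|_{Z(I)}=\|u\|_{L^\infty_t(I;L^2_x)}+\|u\|_{S(I)} .
\end{equation*}
All solutions are understood to satisfy Duhamel's formula and to lie in $C(I;L^2)\cap S(I)$ for compact $I$. An $H^1$ solution is also continuous in $H^1$. It \emph{scatters forward} if $e^{t\partial_x^3}u(t)$ converges in $H^1$ as $t\to+\infty$; backward scattering is defined likewise.

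For $p>5$ let $\kappa=(1-s)/s$, and consider the scale invariant conditions
\begin{align}
E(u_0)M(u_0)^\kappa&<E(Q_p)M(Q_p)^\kappa,\label{ME}\\
\|u_0'\|_2\|u_0\|_2^\kappa&<\|Q_p'\|_2\|Q_p\|_2^\kappa.\label{MG}
\end{align}
The local theory of Kenig, Ponce and Vega \cite{KPV} and the sharp Gagliardo--Nirenberg inequality \cite{We} lead to the following result.

\begin{TA}$($Farah, Linares and Pastor \cite{FLP}$)$
If $u_0\in H^1(\R)$ satisfies \eqref{ME} and \eqref{MG}, then the solution of \eqref{GKDV} is global and bounded in $H^1(\R)$.
\end{TA}

It is stated in \cite{FLP} for integer powers. The argument, which we recall in Section \ref{S:5}, works for real $p>5$.

The solutions in Theorem A are expected to scatter. For the nonlinear Schr\"odinger equation the corresponding statement is known \cite{DHR,FXC}, and its proof rests on a virial identity which is coercive all the way up to the ground state. The usual substitute for \eqref{GKDV} is Tao's monotonicity formula \cite{Ta}. With the defocusing sign it yields scattering for all data, as shown by Dodson \cite{D2} for $p=5$ and by Farah, Linares, Pastor and Visciglia \cite{FLPV} for odd $p>5$. With the focusing sign it was recently used in \cite{Foc} to prove scattering for odd $p>5$, under restrictions additional to \eqref{ME} and \eqref{MG}.

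The focusing critical problem was reduced to a rigidity statement by Killip, Kwon, Shao and Visan \cite{KKSV} and has now been solved; see also \cite{Res}.

\begin{TB}$($Zhang, Liu and Li \cite[Theorems 1.5 and 1.9]{ZLL}$)$
Let $p=5$, and let $U$ be a solution of \eqref{GKDV} with $U(0)\in L^2(\R)$ and maximal lifespan $(T_-,T_+)$.
\begin{enumerate}[(i)]
\item If $M(U)<M(Q)$, then $U$ is global and $\|U\|_{S(\R)}<\infty$.
\item If $M(U)=M(Q)$ and $\|U\|_{S((T_-,0])}=\|U\|_{S([0,T_+))}=\infty$, then $U$ is a soliton.
\end{enumerate}
\end{TB}

The proof in \cite{ZLL} starts from a way of writing the energy as the integral of a square which is special to $p=5$. The dynamics also change as soon as $p>5$: the solitons become exponentially unstable (see \cite{Co}), and self-similar blow-up appears \cite{Ko,La}.

Our aim is to prove the sharp scattering statement for all $p>5$ close to $5$. Perturbing Theorem B does not suffice for this. It only shows that a solution which does not scatter stays $L^2$-close to the solitons, and the threshold \eqref{ME} lies inside that neighborhood. Moreover, the scale of the nearby soliton is only confined to a range of ratio $e^{c/(p-5)}$, and there is no closeness in $H^1$ at that scale. The Liouville theorems of Martel and Merle \cite{MM1,MM2} concern a fixed equation, $H^1$-closeness and a fixed range of scales. We need a version which is free of these restrictions.

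We call an $H^1$ solution $u$ \emph{$\alpha$-trapped} on an interval $J$ if $|u|\leq1$ on $J\times\R$ and, for every $t\in J$,
\begin{equation}\label{TRAP}
\|u(t)-Q_{\lambda,y}\|_2\leq\alpha\quad\text{for some $(\lambda,y)$ with }\tfrac12\leq\lambda^s\leq2 .
\end{equation}

\begin{theorem}\label{LIOU}
There exist $p_1>5$ and $\alpha_1>0$ with the following property. Let $5<p<p_1$ and let $u$ be $\alpha_1$-trapped on $\R$. Suppose that for some function $x(t)$
\begin{equation}\label{TIGHT}
\lim_{R\to\infty}\ \sup_{t\in\R}\int_{|x-x(t)|>R}u^2(t,x)\,dx=0 .
\end{equation}
Then $u$ is a soliton.
\end{theorem}

Together with Theorem B, this describes every solution whose mass, measured in a scale invariant way, is at most slightly above the critical one.

\begin{theorem}\label{DICH}
There exist $p_2>5$ and $\delta_0>0$ with the following property. Let $5<p<p_2$ and let $u$ be an $H^1$ solution on $[0,\infty)$ such that
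\begin{equation}\label{EFF}
M(u)\,\|u\|_{L^\infty([0,\infty)\times\R)}^{(p-5)/2}\leq M(Q)+\delta_0 .
\end{equation}
Then either $\|u\|_{S([0,\infty))}<\infty$ and $u$ scatters forward, or there are a sign, a number $\lambda_\infty>0$ and a function $x(t)$ such that
\begin{equation}\label{WEAK}
u(t,\cdot+x(t))\rightharpoonup\pm Q_{\lambda_\infty,0}\quad\text{weakly in $H^1(\R)$ as }t\to+\infty .
\end{equation}
\end{theorem}

\begin{remark}
There is no hypothesis on the energy, and $\delta_0$ does not depend on $p$. When $M(u)=M(Q_p)$, condition \eqref{EFF} allows amplitudes of size $e^{c/(p-5)}$.
\end{remark}

Below the ground state the second alternative is impossible. This gives our main result.

\begin{theorem}\label{SCAT}
There exists $p_0>5$ such that for $5<p<p_0$ and every $u_0\in H^1(\R)$ satisfying \eqref{ME} and \eqref{MG}, the solution of \eqref{GKDV} belongs to $S(\R)$ and scatters in both time directions.
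\end{theorem}

The solitons show that the strict inequalities cannot be relaxed. At the threshold itself we obtain the following.

\begin{corollary}\label{THR}
Let $5<p<p_0$. Suppose that $u_0\in H^1(\R)$ satisfies \eqref{MG} and gives equality in \eqref{ME}, and rescale so that $M(u_0)=M(Q_p)$. Then $u$ is global and scatters in at least one time direction. In the other direction it either scatters or converges strongly in $H^1(\R)$, modulo translations, to $Q_p$ or to $-Q_p$.
\end{corollary}

\begin{remark}
The number $p_0$ comes from compactness arguments and is not explicit. We do not prove the sharp scattering statement for all $p>5$, nor for any particular integer power.
\end{remark}

Section \ref{S:2} collects the Cauchy theory and the properties of a one-sided cutoff function. Theorem \ref{LIOU} is proved in Section \ref{S:3}, without using Theorem B. Theorem \ref{DICH} is proved in Section \ref{S:4}, and Theorem \ref{SCAT} and Corollary \ref{THR} in Section \ref{S:5}. Throughout, $5\leq p\leq6$. The constants $c$, $C$ and $C_T$ are independent of $p$ and of the solution, unless otherwise stated.

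\section{Cauchy Theory and the Cutoff Function}\label{S:2}

If $\partial_tz+\partial_x^3z=\partial_xG$ on an interval $I\ni t_0$, then by \cite{KPV}
\begin{equation}\label{LIN}
\|z\|_{Z(I)}\leq C\big(\|z(t_0)\|_2+\|G\|_{L^1_xL^2_t(\R\times I)}\big).
\end{equation}
By H\"older's inequality, the $L^1_xL^2_t$ norm of a product of five functions is at most the product of their $S$ norms. We apply this to nonlinearities $g$ satisfying
\begin{equation}\label{LIP}
g(0)=0,\qquad|g(a)-g(b)|\leq C_0(a^4+b^4)|a-b| .
\end{equation}
The function $\min\{|a|^{p-5},A\}a^5$ satisfies \eqref{LIP} with $C_0$ depending only on $A$. Hence the next lemma applies, uniformly in $p$, to solutions of \eqref{GKDV} with $|u|^{p-5}\leq A$. For $g(a)=a^5$ it is in \cite{KKSV}.

\begin{lemma}\label{STAB}
Let $g$ satisfy \eqref{LIP}, and suppose that on $I\ni t_0$
\begin{equation*}
\partial_tu+\partial_x(\partial_x^2u+g(u))=0,\qquad
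\partial_t\tilde u+\partial_x(\partial_x^2\tilde u+g(\tilde u))=\partial_xe,\qquad\|\tilde u\|_{S(I)}\leq B .
\end{equation*}
If $\varepsilon=\|u(t_0)-\tilde u(t_0)\|_2+\|e\|_{L^1_xL^2_t}$ is small in terms of $B$ and $C_0$, then $\|u-\tilde u\|_{Z(I)}\leq C(B,C_0)\varepsilon$.
\end{lemma}

\begin{proof}
For disjoint intervals $I_k\subset I$, Minkowski's inequality gives $\sum_k\|\tilde u\|_{S(I_k)}^{10}\leq B^{10}$. So $I$ splits into at most $2+(B/b)^{10}$ intervals with $\|\tilde u\|_{S(I_k)}\leq b$, where $t_0$ is one of the endpoints. Let $t_k$ be the endpoint of $I_k$ nearest to $t_0$. By \eqref{LIN} and \eqref{LIP}, $z=u-\tilde u$ satisfies
\begin{equation*}
\|z\|_{Z(I')}\leq C(\|z(t_k)\|_2+\varepsilon)+CC_0\big(b^4+\|z\|_{S(I')}^4\big)\|z\|_{S(I')}
\end{equation*}
on every compact interval $I'\subset I_k$ containing $t_k$. Fix $b$ small. A continuity argument gives $\|z\|_{Z(I_k)}\leq2C(\|z(t_k)\|_2+\varepsilon)$, and we iterate over the intervals.
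\end{proof}

We also need the following standard facts, in which $p$ is fixed.

\begin{lemma}\label{CAUCHY}
\begin{enumerate}[(i)]
\item The IVP \eqref{GKDV} is locally well-posed in $H^1$, on an interval depending only on $\|u_0\|_{H^1}$, and $M$ and $E$ are conserved. An $H^1$ solution which is bounded in $L^\infty$ is bounded in $H^1$.
\item A bounded $H^1$ solution with $\|u\|_{S([0,\infty))}<\infty$ scatters forward.
\item Let $u_n$ be solutions, uniformly bounded in $H^1$, on intervals exhausting $\R$. A subsequence converges locally uniformly on $\R^2$, and weakly in $H^1$ at each time, to an $H^1$ solution on $\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $L^4_xL^\infty_t$ estimate of \cite{KPV} and the Sobolev embedding give
\begin{equation*}
\|e^{-t\partial_x^3}u_0\|_{S(I)}\leq C|I|^{1/10}\|u_0\|_{H^1}.
\end{equation*}
With \eqref{LIN}, this yields a contraction in $\{u:u,\partial_xu\in Z(I)\}$ for short $I$, as in \cite{KPV}. The conservation laws follow by regularization. Also $\|\partial_xu\|_2^2\leq2E+\|u\|_\infty^{p-1}M$, which completes (i).

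For (ii), split $[0,\infty)$ into finitely many intervals on which $u$ is small in $S$, and apply \eqref{LIN} to $\partial_xu$. This gives $\partial_xu\in S([0,\infty))$. Hence $f(u)$ and $\partial_xf(u)$ tend to zero in $L^1_xL^2_t(\R\times[T,\infty))$ as $T\to\infty$, and $e^{t\partial_x^3}u(t)$ is Cauchy in $H^1$ by \eqref{LIN}.

For (iii), $\partial_tu_n$ is bounded in $H^{-2}$, so the Arzel\`a--Ascoli theorem provides a limit which solves the equation in distributions. By the proof of (i) and Fatou's lemma, the limit lies in $S(I)$ for compact $I$. By Lemma \ref{STAB} with $\varepsilon=0$, it coincides with the $H^1$ solution having the same data.
\end{proof}

The next lemma is Kato's weighted energy estimate \cite{Ka}, written for a difference of solutions.

\begin{lemma}\label{KATO}
Let $u$ and $\sigma$ be $H^1$ solutions with $(|u|+|\sigma|)^{p-5}\leq A$, and let $\eta=u-\sigma$. Suppose that $\phi(t,x)$, $\partial_t\phi$ and the first three $x$-derivatives of $\phi$ are bounded, and that $\partial_x\phi\geq0$. Then, with $C=C(A)$,
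\begin{align*}
\frac d{dt}\int\phi\eta^2+3\int\partial_x\phi\,(\partial_x\eta)^2
&\leq\int(\partial_t\phi+\partial_x^3\phi)\eta^2+C\int\partial_x\phi\,(\sigma^4\eta^2+\eta^6)\\
&\qquad+C\int|\phi\,\partial_x\sigma|\,(|\sigma|^3\eta^2+|\eta|^5).
\end{align*}
\end{lemma}

\begin{proof}
Put $N_1=F(u)-F(\sigma)-f(\sigma)\eta$ and $N_2=f(u)-f(\sigma)-f'(\sigma)\eta$. Then
\begin{equation*}
(f(u)-f(\sigma))\partial_x\eta=\partial_xN_1-N_2\,\partial_x\sigma .
\end{equation*}
Multiply the equation for $\eta$ by $2\phi\eta$ and integrate by parts; this is justified by mollifying in $x$. The linear terms are those in the statement. The nonlinear terms equal
\begin{equation*}
2\int\partial_x\phi\,\big((f(u)-f(\sigma))\eta-N_1\big)-2\int\phi\,\partial_x\sigma\,N_2 .
\end{equation*}
We conclude by Taylor's formula, which gives in particular
\begin{equation}\label{N2}
|N_2|\leq C(|\sigma|^3\eta^2+|\eta|^5).
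\end{equation}
\end{proof}

Following Martel and Merle \cite{MM2}, for $\ell>0$ we use the cutoff function
\begin{equation*}
\psi(x)=\frac2\pi\arctan e^{x/4\ell},\qquad\psi'(x)=\frac1{4\pi\ell}\sech\frac x{4\ell}.
\end{equation*}
It increases from $0$ to $1$ and satisfies $\psi(-x)=1-\psi(x)$, as well as
\begin{equation}\label{PSI}
|\psi''|\leq\frac{\psi'}{4\ell},\qquad\psi'''\leq\frac{\psi'}{16\ell^2},\qquad\psi+\ell\psi'\leq Ce^{x/4\ell}.
\end{equation}
Finally, for any bounded weight $\omega>0$ with $|\omega'|\leq\omega/\ell$,
\begin{equation}\label{GN}
\int\omega v^6\leq C\|v\|_2^4\int\omega\big((v')^2+\ell^{-2}v^2\big),\qquad v\in H^1(\R).
\end{equation}
Indeed, the left side is at most $\|v\|_2^2\|\sqrt\omega\,v^2\|_\infty^2$, and we bound $\|\sqrt\omega\,v^2\|_\infty\leq\|(\sqrt\omega\,v^2)'\|_1$ by the Cauchy--Schwarz inequality.

\section{Proof of Theorem \ref{LIOU}}\label{S:3}

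The proof follows the scheme of \cite{MM1}: monotonicity gives exponential decay, and a limiting procedure reduces the problem to the linearized equation. We first prove two lemmas. The second will be used again in Section \ref{S:4}.

Let $X^k=\{v:\cosh(x/32)v\in H^k(\R)\}$ and $X=X^0=L^2(e^{|x|/16}dx)$. Set
\begin{equation*}
L_p=-\partial_x^2+1-pQ_p^{p-1},\qquad\Lambda Q_p=\nu Q_p+xQ_p',\qquad\mathcal N_p=\operatorname{span}\{Q_p',\Lambda Q_p\},
\end{equation*}
and drop the index when $p=5$. Recall that
\begin{equation*}
LQ'=0,\qquad LQ=-4Q^5,\qquad L\Lambda Q=-2Q,\qquad(\Lambda Q,Q)=0 .
\end{equation*}

The first lemma is a form of the linear Liouville theorem of \cite{MM1}. We give a short proof. The unknown $q$ below is, up to a constant, the linearization at $Q$ of the function whose square is the modified energy density in \cite{ZLL}. The use of an exponential weight at the soliton goes back to Pego and Weinstein \cite{PW}.

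\begin{lemma}\label{LINEAR}
Let $w:\R\to X$ be a weakly continuous solution of $\partial_tw=\partial_xLw$. If $\sup_t\dist_X(w(t),\mathcal N)<\infty$, then $w(t)\in\mathcal N$ for all $t$.
\end{lemma}

\begin{proof}
After convolving in time with a test function, we may assume that $w\in C^\infty(\R;X)$ and that each $\partial_t^jw$ stays at bounded distance from $\mathcal N$. Suppose that $\partial_tv+\partial_x^3v=a\partial_xv+bv$, where $a(x)$ and $b(x)$ are bounded with all their derivatives. Solving for $\partial_x^3v$ gives
\begin{equation}\label{BOOT}
\|v\|_{X^{k+1}}\leq C_k(\|v\|_{X^k}+\|\partial_tv\|_{X^k}),\qquad k\in\mathbb Z .
\end{equation}
Applying this to each $\partial_t^jw$, we see that $w\in C^\infty(\R;X^k)$ for all $k$.

Let $\Psi(x)=\int_0^x\Lambda Q$. This function is bounded and odd, and it is orthogonal to $\mathcal N$. Hence $(w,\Psi)$ is bounded in time. Since
\begin{equation*}
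\frac d{dt}(w,Q)=0,\qquad\frac d{dt}(w,\Psi)=-(w,L\Lambda Q)=2(w,Q),
\end{equation*}
it follows that $(w,Q)=0$. We may therefore define
\begin{equation*}
h=Q^{-2}\int_{-\infty}^xQw=-Q^{-2}\int_x^\infty Qw,\qquad q=Qh_{xx},
\end{equation*}
so that $w=Qh_x+2Q'h$. The choices $h=1$ and $h=x$ give $w=2Q'$ and $w=2\Lambda Q$. Thus $q=0$ if and only if $w\in\mathcal N$.

Let $\tau=\tanh2x$. Then $Q'=-\tau Q$, $Q^4=3(1-\tau^2)$ and $\tau'=2(1-\tau^2)$, and we find
\begin{equation*}
q=w_x+3\tau w+4Qh,\qquad|Qh|(x)\leq C\int e^{-|x-x'|}|w(x')|\,dx' .
\end{equation*}
Hence $w\mapsto q$ is bounded from $X\cap Q^\perp$ to $X^{-1}$. As it vanishes on $\mathcal N$, every $\partial_t^jq$ is bounded in $X^{-1}$, uniformly for $t\in\R$.

We now compute the equation for $q$. From $LQ'=0$ and $LQ=-4Q^5$,
\begin{equation*}
Lw=-Qh_{xxx}-4Q'h_{xx}-4Qh_x .
\end{equation*}
Using $QQ''=Q^2-Q^6$ and $(Q')^2=Q^2-Q^6/3$, this gives
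\begin{equation*}
Q\,\partial_xLw=-\partial_x\big(Q^2h_{xxx}+3QQ'h_{xx}+2Q^2h_x\big).
\end{equation*}
Integrating from $-\infty$, we obtain $h_t=-h_{xxx}+3\tau h_{xx}-2h_x$. Differentiate twice and multiply by $Q$. With $D=Q\partial_xQ^{-1}=\partial_x+\tau$, the result is
\begin{align*}
q_t&=-D^3q+3D^2(\tau q)-2Dq\\
&=-q_{xxx}+(3\tau'+3\tau^2-2)q_x+(2\tau''+6\tau\tau'+2\tau^3-2\tau)q\\
&=-q_{xxx}+(1+Q^4)q_x+\tfrac12(Q^4)'q .
\end{align*}
By \eqref{BOOT}, $q$ is bounded in every $X^k$, uniformly in time. For $\theta=1/16$,
\begin{equation*}
\frac d{dt}\int e^{\theta x}q^2=-\theta\int e^{\theta x}\big(3q_x^2+(1-\theta^2+Q^4)q^2\big)\leq-\frac\theta2\int e^{\theta x}q^2 .
\end{equation*}
Since $\int e^{\theta x}q^2$ stays bounded as $t\to-\infty$, it vanishes identically.
\end{proof}

Next we describe the motion of a trapped solution. If $1/3\leq\lambda^s\leq3$ and $\|Q_{\lambda',y'}-Q_{\lambda,y}\|_2\leq c$, then
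\begin{equation}\label{PARAM}
\Big|\frac{\lambda'}\lambda-1\Big|+\frac{|y'-y|}\lambda\leq C\|Q_{\lambda',y'}-Q_{\lambda,y}\|_2 .
\end{equation}
To see this, rescale to $(\lambda,y)=(1,0)$. The normalized inner product of $Q_p$ and $Q_{\lambda',y'}$ equals $1$ only at $(1,0)$. It tends to zero, uniformly in $p$, when $(\log\lambda',y')\to\infty$. So $(\lambda',y')$ is near $(1,0)$, and \eqref{PARAM} follows from the linear independence of $Q_p'$ and $\Lambda Q_p$.

Let $p>5$ and let $u$ be $\alpha$-trapped on $J$, where $\alpha$ is small and $J$ is $\R$ or a half-line $[t_0,\infty)$. Define
\begin{equation*}
d(t)=\inf_{\lambda>0,\ y\in\R}\|u(t)-Q_{\lambda,y}\|_2\leq\alpha .
\end{equation*}
By \eqref{PARAM} the infimum is attained at some $(\lambda(t),y(t))$, and $1/3\leq\lambda(t)^s\leq3$. From now on $\psi$ is the cutoff function with
\begin{equation*}
\ell=\sup_{t\in J}\lambda(t)<\infty .
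\end{equation*}
Let $\sigma^{t'}$ be the soliton which equals $Q_{\lambda(t'),y(t')}$ at time $t'$. Since $\nu(p-5)=4s$, we have $|\sigma^{t'}|^{p-5}\leq C$. If $\alpha$ is small in terms of $T$, Lemma \ref{STAB} gives
\begin{equation}\label{SHADOW}
\|u-\sigma^{t'}\|_{Z(I)}\leq C_T\,d(t'),\qquad I=\{t\in J:|t-t'|\leq T\lambda(t')^3\}.
\end{equation}

Define $t_{k+1}=t_k+\lambda(t_k)^3$ for $k\geq0$. If $J=\R$, take $t_0=0$ and also set $t_{k-1}=t_k-\lambda(t_k)^3$ for $k\leq0$. The intervals $I_k=[t_k,t_{k+1}]$ cover $J$. Write $\lambda_k=\lambda(t_k)$ and $\sigma_k=\sigma^{t_k}$, and let $Y$ be the piecewise linear function with $Y(t_k)=y(t_k)$. By \eqref{PARAM} and \eqref{SHADOW}, for $t\in I_k$,
\begin{equation}\label{STEPS}
\begin{gathered}
\frac{|I_k|}{\lambda_k^3},\ \frac{\lambda(t)}{\lambda_k},\ \lambda_k^2Y'(t)\in[1-C\alpha,1+C\alpha],\qquad|Y(t)-y(t)|\leq C\alpha\lambda_k,\\
\|u-\sigma_k\|_{Z(I_k)}\leq C\sup_Jd,\qquad
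\sigma_k+\lambda_k|\partial_x\sigma_k|\leq C\lambda_k^{-1/2}e^{-|x-Y(t)|/\lambda_k}.
\end{gathered}
\end{equation}
These properties are preserved by the reflection $(t,x)\mapsto(-t,-x)$.

For $R\in\R$ put
\begin{equation*}
M_R(t)=\int\psi(x-Y(t)-R)\,u^2(t,x)\,dx .
\end{equation*}
The following is the almost monotonicity of the mass from \cite{MM1}, with constants that depend neither on $p$ nor on the range of scales.

\begin{lemma}\label{MONO}
Let $\alpha$ be small. Let $t'<t''$ belong to $J$, let $R\geq0$, and put $\Delta=\frac12(Y(t'')-Y(t'))$. Then
\begin{align}
M_R(t'')&\leq M_{R+\Delta}(t')+Ce^{-R/4\ell},\label{RIGHT}\\
M_{-R-\Delta}(t'')&\leq M_{-R}(t')+Ce^{-R/4\ell}.\label{LEFT}
\end{align}
\end{lemma}

\begin{proof}
For $t\leq t''$ let
\begin{equation}\label{WEIGHT}
\phi=\psi\Big(x-R-\frac{Y(t)+Y(t'')}2\Big),\qquad
\beta(t)=\exp\Big(-\frac R{4\ell}-\frac{Y(t'')-Y(t)}{8\ell}\Big).
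\end{equation}
Since $Y'\geq1/(2\ell^2)$, \eqref{PSI} gives
\begin{equation}\label{PHI}
\partial_t\phi+\partial_x^3\phi\leq-\frac3{16\ell^2}\partial_x\phi,\qquad
\phi+\ell\,\partial_x\phi\leq C\beta(t)e^{|x-Y(t)|/4\ell}.
\end{equation}
Write $\mathcal D(v)=\int\partial_x\phi\,((\partial_xv)^2+\ell^{-2}v^2)$. Lemma \ref{KATO} with $\sigma=0$ yields
\begin{equation*}
\frac d{dt}\int\phi u^2\leq-\frac3{16}\mathcal D(u)+C\int\partial_x\phi\,u^6 .
\end{equation*}
For $t\in I_k$, we apply \eqref{GN} to $u-\sigma_k$ and get
\begin{equation*}
\int\partial_x\phi\,u^6\leq C\int\partial_x\phi\,\sigma_k^6+C\alpha^4\big(\mathcal D(u)+\mathcal D(\sigma_k)\big).
\end{equation*}
The term $\mathcal D(u)$ is absorbed. By \eqref{STEPS}, \eqref{PHI} and $\lambda_k\leq\ell$, the other two terms are at most
\begin{equation*}
C\ell^{-1}\lambda_k^{-2}\beta\leq C\ell^{-1}Y'\beta=8C\beta' .
\end{equation*}
Integrating over $[t',t'']$ proves \eqref{RIGHT}. The reflection replaces $M_R(t)$ by $M(u)-M_{-R}(-t)$, and so turns \eqref{RIGHT} into \eqref{LEFT}.
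\end{proof}

We turn to Theorem \ref{LIOU}. Suppose it fails. Then there are $p_n\downarrow5$, $\alpha_n\to0$ and solutions $u_n$ which are $\alpha_n$-trapped on $\R$, satisfy \eqref{TIGHT} and are not solitons. We mostly omit the index $n$. Put
\begin{equation*}
\delta=\sup_{t\in\R}d(t)\in(0,\alpha].
\end{equation*}
A fixed amount of mass lies within distance $\ell$ of $Y(t)$. So $x(t)-Y(t)$ is bounded, and \eqref{TIGHT} holds with $x(t)=Y(t)$. No uniformity in $n$ is assumed in \eqref{TIGHT}.

\medskip
\underline{Step 1: the scale is almost constant.}
Let $t'\to-\infty$ in \eqref{RIGHT} and $t''\to+\infty$ in \eqref{LEFT}. In both cases $\Delta\to\infty$, so \eqref{TIGHT} gives
\begin{equation*}
\int_{|x-Y(t)|>R}u^2(t,x)\,dx\leq Ce^{-R/4\ell},\qquad t\in\R,\ R\geq0 .
\end{equation*}
In particular $u(t)$ is bounded in $L^1$. Testing the equation against a dilated bump function shows that $\int u\,dx$ is conserved. We use this invariant to control the scale, an idea of Merle \cite{Me}.

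The function $v=u(t)-Q_{\lambda(t),y(t)}$ satisfies $\|v\|_2\leq\alpha$ and $\|(x-Y(t))v\|_2\leq C\ell$. Hence
\begin{equation*}
\Big|\int u\,dx-\lambda(t)^{\frac12+s}\int Q_p\,dx\Big|\leq\|v\|_1\leq C\|v\|_2^{1/2}\|(x-Y(t))v\|_2^{1/2}\leq C\sqrt{\alpha\ell}.
\end{equation*}
Compare an arbitrary time with a sequence of times along which $\lambda\to\ell$. Since $\ell^s\geq1/3$, we get $1-(\lambda(t)/\ell)^{1/2+s}\leq C\sqrt\alpha$. For large $n$, therefore,
\begin{equation}\label{SCALE}
\ell/2\leq\lambda(t)\leq\ell,\qquad t\in\R .
\end{equation}

\medskip
\underline{Step 2: decay of the remainder.}
Let $\eta=u-\sigma_k$ on $[t_k,t_{k+1})$. We claim that
\begin{equation}\label{DECAY}
\int e^{|x-Y(t)|/8\ell}\eta^2(t,x)\,dx\leq C\delta^2,\qquad t\in\R .
\end{equation}
Fix $t''\in\R$ and $R\geq0$, and take $\phi$ and $\beta$ as in \eqref{WEIGHT}. Apply Lemma \ref{KATO} on $I_k$ with $\sigma=\sigma_k$. The term $\int\partial_x\phi\,\eta^6$ is absorbed by means of \eqref{GN}. By \eqref{STEPS}, \eqref{PHI} and \eqref{SCALE}, what remains is
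\begin{equation*}
\frac d{dt}\int\phi\eta^2\leq C\beta(t)\Big(\ell^{-3}\|\eta\|_2^2+\ell^{-3/2}\int|\eta|^5\Big).
\end{equation*}
The Cauchy--Schwarz inequality in time gives
\begin{equation}\label{L5}
\int_I\!\int|\eta|^5\,dx\,dt\leq|I|^{1/2}\|\eta\|_{S(I)}^5 .
\end{equation}
So $\int\phi\eta^2$ increases by at most $C\beta(t_k)\delta^2$ in the interior of $I_k$.

At time $t_k$ we have $\|\sigma_k-\sigma_{k-1}\|_2\leq C\delta$. By \eqref{PARAM},
\begin{equation*}
|\sigma_k-\sigma_{k-1}|\leq C\delta\ell^{-1/2}e^{-|x-Y(t_k)|/2\ell}.
\end{equation*}
The jump of $\int\phi\eta^2$ at $t_k$ is thus at most $C\delta\|\phi(\sigma_k-\sigma_{k-1})\|_2\leq C\beta(t_k)\delta^2$.

Since $Y(t_{k+1})-Y(t_k)\geq\ell/4$, the sum of $\beta(t_k)$ over $t_k\leq t''$ is at most $Ce^{-R/4\ell}$. Moreover $\int\phi\eta^2\to0$ as $t\to-\infty$, by \eqref{TIGHT}. We conclude that
\begin{equation*}
\int_{x>Y(t'')+R}\eta^2(t'',x)\,dx\leq C\delta^2e^{-R/4\ell}.
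\end{equation*}
Reflection gives the same bound on the left, and \eqref{DECAY} follows by integration in $R$.

\medskip
\underline{Step 3: comparison with a single soliton.}
Choose a time at which $d\geq\delta/2$. By translation and scaling we may assume that this time is $0$ and that $(\lambda(0),y(0))=(1,0)$; then $1\leq\ell\leq2$. The scaling multiplies all $L^2$ and $S$ norms by the same factor in $[1/3,3]$. It replaces $|u|\leq1$ by $|u|^{p-5}\leq81$, which suffices for Lemmas \ref{STAB} and \ref{KATO}. So the preceding estimates remain valid. Now $\sigma^0=Q_p(x-t)$, and we set
\begin{equation*}
\zeta(t,x)=u(t,x+t)-Q_p(x).
\end{equation*}

Fix $T$ and let $n$ be large. By \eqref{SHADOW}, $\|u-\sigma^0\|_{Z([-T,T])}\leq C_T\delta$. If $t\in I_k\cap[-T,T]$, then by \eqref{PARAM} the parameters of $\sigma_k(t,\cdot+t)$ are within $C_T\delta$ of $(1,0)$. In particular $|Y(t)-t|\leq1$. Expand $\sigma_k(t,\cdot+t)$ to first order in these parameters and use \eqref{DECAY}. This gives
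\begin{equation}\label{ZETA}
\|\zeta(t)\|_X\leq C_T\delta,\qquad\dist_X(\zeta(t),\mathcal N_p)\leq C\delta+C_T\delta^2,\qquad|t|\leq T,
\end{equation}
where $C$ does not depend on $T$.

The decay in \eqref{ZETA} yields a gain of one derivative. Apply Lemma \ref{KATO} on $[0,1]$ with $\sigma=\sigma^0$ and $\phi=r\tanh(x/r)$, $r\geq2$. The boundary terms are at most $C\delta^2$ by \eqref{ZETA}, and $|\phi\,\partial_x\sigma^0|\leq C$. We absorb the sextic term by \eqref{GN} and bound the quintic term by \eqref{L5}. Letting $r\to\infty$, we obtain
\begin{equation*}
\int_0^1\|\partial_x\zeta(t)\|_2^2\,dt\leq C\delta^2 .
\end{equation*}
Hence there is $t_n^*\in[0,1]$ with
\begin{equation}\label{H1}
\|\zeta(t_n^*)\|_{H^1}+\|\zeta(t_n^*)\|_X\leq C\delta .
\end{equation}

By \eqref{SHADOW} with $t'=t_n^*$, we have $\delta/2\leq d(0)\leq Cd(t_n^*)$. Let $\pi$ be the $L^2$ projection of $\zeta(t_n^*)$ onto $\mathcal N_p$. Then $Q_p+\pi$ is within $C\delta^2$ of some $Q_{\lambda,y}$ in $L^2$, so $d(t_n^*)\leq\|\zeta(t_n^*)-\pi\|_2+C\delta^2$. Thus
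\begin{equation}\label{LOWER}
\dist_{L^2}(\zeta(t_n^*),\mathcal N_p)\geq c\delta .
\end{equation}

\medskip
\underline{Step 4: passage to the limit.}
The functions $w_n=\zeta/\delta$ satisfy
\begin{equation*}
\partial_tw_n=\partial_x\big(L_{p_n}w_n-\delta^{-1}N_2\big),\qquad N_2=f(Q_p+\zeta)-f(Q_p)-f'(Q_p)\zeta .
\end{equation*}
By \eqref{N2} and \eqref{L5}, $\|N_2\|_{L^1([-T,T]\times\R)}\leq C_T\delta^2$. For each $\varphi\in C_c^\infty(\R)$, the functions $(w_n(t),\varphi)$ are therefore uniformly Lipschitz on $[-T,T]$, up to an error $O(\delta)$.

By \eqref{ZETA}, a subsequence of $w_n(t)$ converges weakly in $X$, locally uniformly in $t$. The limit $w$ is a weakly continuous solution of $\partial_tw=\partial_xLw$, and $\dist_X(w(t),\mathcal N)\leq C$ for all $t\in\R$. Lemma \ref{LINEAR} gives $w(t)\in\mathcal N$ for all $t$.

We may assume that $t_n^*\to t^*$. The embedding $H^1\cap X\subset L^2$ is compact, so \eqref{H1} shows that $w_n(t_n^*)\to w(t^*)\in\mathcal N$ strongly in $L^2$. This contradicts \eqref{LOWER}, and Theorem \ref{LIOU} is proved. \qed

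\section{Proof of Theorem \ref{DICH}}\label{S:4}

We first show that a solution which does not scatter is eventually trapped, and then apply Theorem \ref{LIOU} to its weak limits.

We use the Airy profile decomposition of Shao \cite{Sh}, in the form given in \cite[Section 2]{KKSV}. Let $b_n$ be real and bounded in $L^2(\R)$. Along a subsequence, for every $N$,
\begin{equation}\label{PROFILE}
b_n=\sum_{j=1}^Nb_n^j+r_n^N,\qquad
b_n^j(x)=(\lambda_n^j)^{-1/2}\Big[e^{-t_n^j\partial_x^3}\operatorname{Re}\big(e^{i\xi_n^j\cdot}\,\Phi^j\big)\Big]\Big(\frac{x-x_n^j}{\lambda_n^j}\Big),
\end{equation}
with $\Phi^j\in L^2(\R;\mathbb C)$. For each $j$, one of two cases occurs:
\begin{itemize}
\item $\xi_n^j\equiv0$, $\Phi^j$ is real, and $t_n^j\equiv0$ or $t_n^j\to\pm\infty$;
\item $\xi_n^j\to\infty$, and $\xi_n^jt_n^j$ has a limit in $[-\infty,\infty]$.
\end{itemize}
With $m_j=\lim_nM(b_n^j)$,
\begin{equation}\label{REM}
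M(b_n)=\sum_{j=1}^Nm_j+M(r_n^N)+o(1),\qquad
\lim_{N\to\infty}\limsup_{n\to\infty}\|e^{-t\partial_x^3}r_n^N\|_{S(\R)}=0 .
\end{equation}
For $\varphi\in C_c^\infty(\R^2;\mathbb C)$ define
\begin{equation*}
W_n^j[\varphi](t,x)=(\lambda_n^j)^{-1/2}\operatorname{Re}\big[e^{i(\xi x'+\xi^3t')}\varphi(\vartheta t',x'+3\xi^2t')\big],
\end{equation*}
where $\xi=\xi_n^j$, $\vartheta=\max\{1,3\xi\}$, $t'=t_n^j+t/(\lambda_n^j)^3$ and $x'=(x-x_n^j)/\lambda_n^j$. The orthogonality of the parameters gives, by \cite[Section 2]{KKSV},
\begin{equation}\label{DECOUPLE}
\lim_{n\to\infty}\|W_n^j[\varphi]\,W_n^k[\tilde\varphi]\|_{L_x^{5/2}L_t^5}=0,\qquad j\neq k .
\end{equation}

\begin{lemma}\label{NONLIN}
Let $0\leq\gamma\leq1$ and $m_j\leq M(Q)$. If $\xi_n^j\equiv0$, assume also that $\gamma^{1/2}m_j<M(Q)$. Then for large $n$ there are global solutions $v_n^j$ of
\begin{equation*}
\partial_tv+\partial_x(\partial_x^2v+\gamma v^5)=0
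\end{equation*}
such that $\|v_n^j(0)-b_n^j\|_2\to0$. They are bounded in $S(\R)$, and for each $\varepsilon>0$ there is $\varphi\in C_c^\infty$ with
\begin{equation}\label{APPROX}
\limsup_{n\to\infty}\|v_n^j-W_n^j[\varphi]\|_{S(\R)}\leq\varepsilon .
\end{equation}
\end{lemma}

\begin{proof}
If $\gamma>0$, multiplication by $\gamma^{1/4}$ reduces the problem to $\gamma=1$.

Suppose $\xi_n^j\equiv0$. Take the solution with data $\Phi^j$ if $t_n^j\equiv0$, and the solution asymptotic to $e^{-t\partial_x^3}\Phi^j$ at $\pm\infty$ if $t_n^j\to\pm\infty$. By Theorem B(i) it lies in $S(\R)$, where $C_c^\infty$ is dense. We obtain $v_n^j$ by rescaling and translating it.

Suppose $\xi_n^j\to\infty$. The conclusion is then \cite[Theorem 4.1]{KKSV}, which has two hypotheses. The first is $\|\Phi^j\|_2^2<2\sqrt{6/5}\,M(Q)$, and it holds because $\|\Phi^j\|_2^2=2m_j$. The second is the global spacetime bound for the focusing quintic Schr\"odinger equation below the ground state mass, which was proved by Dodson \cite{D1}.

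Finally, for small $\gamma>0$ the solution differs from the free evolution of its data by $O(\gamma)$ in $S(\R)$, by Lemma \ref{STAB}. Letting $\gamma\to0$ gives the case $\gamma=0$.
\end{proof}

In the next lemma $f$ is not uniformly close to the quintic power, because $|u|^{p-5}$ varies between $0$ and $1$. However, it is asymptotically constant on each profile.

\begin{lemma}\label{TRAPPING}
For every $\alpha>0$ there are $p_*>5$, $\delta_*>0$ and $K<\infty$ with the following property. Let $5<p<p_*$, and let $u$ be an $H^1$ solution on an interval $J$ with $|u|\leq1$ and $M(u)\leq M(Q)+\delta_*$. If $t\in J$ and
\begin{equation*}
\|u\|_{S(J\cap(-\infty,t])}\geq K,\qquad\|u\|_{S(J\cap[t,\infty))}\geq K,
\end{equation*}
then $u(t)$ or $-u(t)$ satisfies \eqref{TRAP}.
\end{lemma}

\begin{proof}
Take $p_n\downarrow5$ and solutions $u_n$ on intervals $J_n\ni0$ with $|u_n|\leq1$, $\limsup M(u_n)\leq M(Q)$ and
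\begin{equation}\label{BLOW}
\|u_n\|_{S(J_n\cap(-\infty,0])}\to\infty,\qquad\|u_n\|_{S(J_n\cap[0,\infty))}\to\infty .
\end{equation}
It suffices to verify \eqref{TRAP} for $\pm u_n(0)$ along a subsequence.

The function $u_n$ solves the equation with nonlinearity
\begin{equation*}
g_n(a)=\Gamma_n(a)a^5,\qquad\Gamma_n(a)=\min\{|a|,1\}^{p_n-5},
\end{equation*}
and $g_n$ satisfies \eqref{LIP} uniformly in $n$. Apply \eqref{PROFILE} to $b_n=u_n(0)$. After a diagonal extraction, the limits
\begin{equation*}
\gamma_j=\lim_{n\to\infty}\Gamma_n\big((\lambda_n^j)^{-1/2}\big)\in[0,1]
\end{equation*}
exist. For all $\mu>0$ and $a\in\R$ we have
\begin{equation*}
|a|\,|\Gamma_n(\mu a)-\Gamma_n(\mu)|\leq|a|\,\big||a|^{p_n-5}-1\big|,
\end{equation*}
and the right side tends to zero uniformly for bounded $a$. Furthermore, $|\varphi(\vartheta t',x'+3\xi^2t')|^4$ is bounded in $L^1_{x'}L^2_{t'}$, uniformly in $n$. Indeed, for large $\xi$ its support has length $O(\xi)$ in $x'$, and length $O(\xi^{-2})$ in $t'$ for each $x'$. It follows that
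\begin{equation}\label{FREEZE}
\lim_{n\to\infty}\big\|g_n(W_n^j[\varphi])-\gamma_jW_n^j[\varphi]^5\big\|_{L^1_xL^2_t}=0 .
\end{equation}

\medskip
\underline{Case 1: Lemma \ref{NONLIN} applies to every $j$, with $\gamma=\gamma_j$.}
Set
\begin{equation*}
\tilde u_n=\sum_{j=1}^Nv_n^j+e^{-t\partial_x^3}r_n^N,\qquad e_n=g_n(\tilde u_n)-\sum_{j=1}^N\gamma_j(v_n^j)^5 .
\end{equation*}
Then $\tilde u_n$ solves the equation for $g_n$ with error $\partial_xe_n$, and $\|\tilde u_n(0)-u_n(0)\|_2\to0$. By \eqref{DECOUPLE} and \eqref{APPROX}, $(v_n^j)^4v_n^k\to0$ in $L^1_xL^2_t$ for $j\neq k$. Hence
\begin{equation*}
\limsup_{n\to\infty}\Big\|\sum_{j=1}^Nv_n^j\Big\|_{S(\R)}^5\leq\sum_{j\geq1}\limsup_{n\to\infty}\|v_n^j\|_{S(\R)}^5 .
\end{equation*}
The right side is finite and independent of $N$. Indeed $\sum m_j\leq M(Q)$, and for small $m_j$ Lemma \ref{STAB} with $\tilde u=0$ bounds the $j$-th term by $Cm_j^{5/2}$.

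Write $V=\sum_{j\leq N}v_n^j$ and $\rho=e^{-t\partial_x^3}r_n^N$. By \eqref{LIP},
\begin{equation*}
|e_n|\leq C(V^4+\rho^4)|\rho|+C_N\sum_{j\neq k}(v_n^j)^4|v_n^k|+\sum_{j}|g_n(v_n^j)-\gamma_j(v_n^j)^5| .
\end{equation*}
The first sum tends to zero in $L^1_xL^2_t$, as we have just seen. So does the second, by \eqref{LIP}, \eqref{APPROX} and \eqref{FREEZE}. With \eqref{REM} we get
\begin{equation*}
\lim_{N\to\infty}\limsup_{n\to\infty}\|e_n\|_{L^1_xL^2_t}=0 .
\end{equation*}
Fix $N$ large. Lemma \ref{STAB} then bounds $\|u_n\|_{S(J_n)}$ uniformly for large $n$, contrary to \eqref{BLOW}.

\medskip
\underline{Case 2: for some $j$, $\xi_n^j\equiv0$, $\gamma_j=1$ and $m_j=M(Q)$.}
By \eqref{REM}, $\|u_n(0)-b_n^j\|_2\to0$. If $t_n^j\to\pm\infty$, the free evolution of $u_n(0)$ tends to zero in $S(\{\pm t\geq0\})$. Using it as $\tilde u$ in Lemma \ref{STAB} contradicts \eqref{BLOW}. So $t_n^j\equiv0$.

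Let $U$ be the maximal solution of the quintic equation with data $\Phi^j$. Suppose its $S$ norm is finite on one side of $t=0$. Then $U$ is global on that side and is a limit of test functions in $S$ there. By \eqref{FREEZE}, we can use the rescaled $U$ as $\tilde u$ in Lemma \ref{STAB}, and again we contradict \eqref{BLOW}. By Theorem B(ii), $U$ is a soliton. After adjusting the parameters,
\begin{equation*}
\Big\|u_n(0)\mp\lambda_n^{-1/2}Q\Big(\frac{\cdot-y_n}{\lambda_n}\Big)\Big\|_2\to0,\qquad\Gamma_n(\lambda_n^{-1/2})\to1 .
\end{equation*}
Since $|u_n|\leq1$, the scales $\lambda_n$ are bounded below. Hence $\lambda_n^{p_n-5}\to1$, and so $\lambda_n^{s}\to1$ for $s=s(p_n)$. As $Q_{p_n}\to Q$ in $L^2$, this proves \eqref{TRAP} for large $n$.
\end{proof}

We can now prove Theorem \ref{DICH}. Fix $\alpha\leq\alpha_1$ small enough for Lemma \ref{MONO}. Take $p_*$, $\delta_*$ and $K$ from Lemma \ref{TRAPPING}, and set $p_2=\min\{p_1,p_*\}$ and $\delta_0=\delta_*$.

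The left side of \eqref{EFF} is scale invariant, because $\nu(p-5)/2=2s$. So if $u\neq0$ we may assume that $\sup|u|=1$ and $M(u)\leq M(Q)+\delta_0$. By Lemma \ref{CAUCHY}, $u$ is bounded in $H^1$, and it scatters forward if $\|u\|_{S([0,\infty))}<\infty$.

Suppose that this norm is infinite. Then Lemma \ref{TRAPPING} applies at all times $t\geq t_0$, for some $t_0$. The sign which it provides is constant, since $u$ is continuous in $L^2$ and the positive and negative solitons in question are a fixed distance apart. Changing the sign of $u$ if necessary, we find that $u$ is $\alpha$-trapped on $[t_0,\infty)$. Let $Y$, $\ell$ and $M_R$ be as in Section \ref{S:3}.

Letting $t''\to\infty$ in \eqref{RIGHT}, with $t'=t_0$, gives
\begin{equation*}
\limsup_{t\to\infty}M_R(t)\leq Ce^{-R/4\ell}.
\end{equation*}
Since $\psi$ is increasing, \eqref{LEFT} gives $M_{-R}(t'')\leq M_{-R}(t')+Ce^{-R/4\ell}$ for $t'<t''$. Put $\chi_R(x)=\psi(x+R)-\psi(x-R)$. By these two bounds, there are numbers $\mu_R$ such that
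\begin{equation}\label{LOCALMASS}
\limsup_{t\to\infty}\Big|\int\chi_R(x-Y(t))\,u^2(t,x)\,dx-\mu_R\Big|\leq Ce^{-R/4\ell}.
\end{equation}

Let $T_n\to\infty$. As $p$ is now fixed, $\lambda(t)$ is bounded below and $Y$ is Lipschitz. By Lemma \ref{CAUCHY}(iii), along a subsequence,
\begin{equation*}
u(T_n+t,Y(T_n)+x)\to v(t,x),\qquad Y(T_n+t)-Y(T_n)\to Y_\infty(t)
\end{equation*}
locally uniformly, where $v$ is an $H^1$ solution on $\R$. For each $t$, the parameters in \eqref{TRAP} for the translated solutions stay in a compact set. By weak lower semicontinuity, $v$ is $\alpha$-trapped on $\R$. Since $\chi_R$ is integrable, \eqref{LOCALMASS} gives
\begin{equation*}
\Big|\int\chi_R(x-Y_\infty(t))\,v^2(t,x)\,dx-\mu_R\Big|\leq Ce^{-R/4\ell},\qquad t\in\R .
\end{equation*}
Now $\chi_R\uparrow1$ as $R\to\infty$, so $\mu_R\to M(v)$. Consequently
\begin{equation*}
\sup_{t\in\R}\int\big(1-\chi_R(x-Y_\infty(t))\big)v^2(t,x)\,dx\to0,
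\end{equation*}
and $v$ satisfies \eqref{TIGHT}. By Theorem \ref{LIOU}, $v$ is a soliton. Thus $v(0)=Q_{\lambda_\infty,y_*}$ with $|y_*|\leq\ell$.

The mass $M(v)=\lim\mu_R$ does not depend on the sequence $T_n$. By \eqref{NORMS} and $s>0$, neither does $\lambda_\infty$. Let $x(t)$ maximize $(u(t),Q_{\lambda_\infty,y})$ over $|y-Y(t)|\leq\ell$. Along the subsequence above, $x(T_n)-Y(T_n)\to y_*$, because $y_*$ is the only maximizer of $y\mapsto(Q_{\lambda_\infty,y_*},Q_{\lambda_\infty,y})$. So every sequence of times tending to infinity has a subsequence along which \eqref{WEAK} holds. Theorem \ref{DICH} follows. \qed

\section{Proofs of Theorem \ref{SCAT} and Corollary \ref{THR}}\label{S:5}

We treat the two statements together. Choose $p_0\in(5,p_2]$ so that, for $5<p<p_0$,
\begin{equation}\label{P0}
M(Q_p)\big(\|Q_p\|_2\|Q_p'\|_2\big)^{(p-5)/4}\leq M(Q)+\delta_0 .
\end{equation}
If $u_0\neq0$, rescale so that $M(u_0)=M(Q_p)$. Then $E(u_0)\leq E(Q_p)$ and $\|u_0'\|_2<\|Q_p'\|_2$.

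Let $r(t)=\|\partial_xu(t)\|_2^2/\|Q_p'\|_2^2$. The sharp Gagliardo--Nirenberg inequality \cite{We} gives
\begin{equation*}
E(u)\geq\Big(\frac{r(t)}2-\frac2{p-1}r(t)^{(p-1)/4}\Big)\|Q_p'\|_2^2 ,
\end{equation*}
and the right side equals $E(Q_p)$ when $r(t)=1$. If $r(t)=1$ at some time, then $u(t)$ is an optimizer with the same mass and gradient norm as $Q_p$, hence a translate of $\pm Q_p$. By uniqueness $u$ is then a soliton, contrary to $r(0)<1$. Therefore $r(t)<1$ throughout, and $u$ is global.

Since $\|u\|_\infty^2\leq\|u\|_2\|\partial_xu\|_2$, \eqref{P0} implies \eqref{EFF}, with $[0,\infty)$ replaced by $\R$. So Theorem \ref{DICH} applies in both time directions.

Suppose that $\|u\|_{S([0,\infty))}=\infty$, so that \eqref{WEAK} holds. By \eqref{NORMS} and weak lower semicontinuity,
\begin{equation*}
\lambda_\infty^s\leq1,\qquad\lambda_\infty^{s-1}\leq\liminf_{t\to\infty}r(t)^{1/2}\leq1 .
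\end{equation*}
As $0<s<1$, this forces $\lambda_\infty=1$ and $r(t)\to1$. Hence the $H^1$ norms converge, and
\begin{equation}\label{STRONG}
u(t,\cdot+x(t))\to\pm Q_p\quad\text{strongly in }H^1(\R).
\end{equation}
In particular $E(u_0)=E(Q_p)$. The same reasoning applies as $t\to-\infty$. Under \eqref{ME} we conclude that $u\in S(\R)$ and that $u$ scatters in both directions. This is Theorem \ref{SCAT}.

For Corollary \ref{THR}, it remains to exclude that the $S$ norm is infinite in both directions. In that case \eqref{STRONG} holds at both ends, so $u$ satisfies \eqref{TIGHT}. Rescale so that $\sup|u|=1$. Lemma \ref{TRAPPING} applies at every time, so $u$ or $-u$ is $\alpha_1$-trapped on $\R$. By Theorem \ref{LIOU}, $u$ is a soliton, which contradicts \eqref{MG}. \qed

\end{document}
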